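\documentclass[a4paper,11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Av}{\mathrm{Av}}
\newcommand{\Cent}{\mathrm{Cent}}
\newcommand{\ind}{\mathrm{ind}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}

\title{\sffamily\bfseries Lower order terms in Malle's conjecture\\ for nilpotent groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

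\begin{document}
\maketitle

\begin{abstract}
For every transitive nilpotent permutation group $G$ and every number field, we prove the strong form of Malle's conjecture with relative error $(\log\log X)^{O(1)}/\log X$. This is optimal up to the iterated logarithm.

We also show that the counting function has an expansion in integral powers of $\log X$, down to an explicit power that is read off from the normal subgroups of $G$.
\end{abstract}

\section{Introduction}
Fix a number field $K$ and a non-trivial, transitive, nilpotent group $G \subseteq S_n$. We study
\[
N(X,G,K) := \#\{L/K : [L:K]=n,\ \Gal(\widetilde L/K)\cong G,\ |N_{K/\Q}(\Delta(L/K))|\le X\},
\]
where $\widetilde L$ is the normal closure and the isomorphism is one of permutation groups. Let $\ind(g)$ be $n$ minus the number of cycles of $g$. Write $a(G)^{-1}$ for the least index of a non-trivial element, and $I(G)$ for the set of elements of that index. These elements all have the same prime order $\ell$. In the regular representation, $\ell$ is the least prime factor of $|G|$ and $I(G)$ consists of all elements of order $\ell$. For a normal subgroup $H$ of $G$, put
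\[
b_H := \frac{\#\{\text{conjugacy classes of $G$ inside } I(G)\cap H\}}{[K(\zeta_\ell):K]}, \qquad b(G,K):=b_G.
\]
The strong form of Malle's conjecture \cite{Malle1,Malle2} predicts that
\begin{equation}\label{eMalle}
N(X,G,K)\sim c\,X^{a(G)}(\log X)^{b(G,K)-1} \quad\text{for some } c>0.
\end{equation}

Wright \cite{Wright} proved this for abelian $G$, where lower order terms and a power saving are also available \cite{Alberts}. In the regular representation, Kl\"uners and Malle \cite{KM} confirmed the exponent $a(G)$. Koymans and Pagano \cite[Theorem 1.1]{KP} then proved (\ref{eMalle}) for regular $G$ with $I(G)$ central. Alberts, Lemke Oliver, Wang and Wood \cite[Corollary 1.2]{ALOWW} obtained an asymptotic, in any representation, whenever the elements of $I(G)$ commute. Beyond the commuting case, Shankar and Varma \cite{SV} counted octic $D_4$-fields over $\Q$. Alberts and Bucur \cite{AB} gave power saving asymptotics for a finite list of further groups, mostly without determining the power of $\log X$, and asymptotics for certain products built from them. Under a hypothesis of Lindel\"of type, they also treated all $G$ for which $I(G)$ is covered by abelian normal subgroups. None of these results applies to the dihedral group of order $16$ in its regular representation.

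Our first theorem needs no hypothesis on $I(G)$, and it gives the rate of convergence in (\ref{eMalle}).

\begin{theorem}\label{tError}
Let $K$ be a number field and let $G$ be a non-trivial, transitive, nilpotent permutation group. There are constants $c,C>0$ such that, as $X\to\infty$,
\[
N(X,G,K)=c\,X^{a(G)}(\log X)^{b(G,K)-1}\left(1+O\left(\frac{(\log\log X)^C}{\log X}\right)\right).
\]
\end{theorem}

One cannot save more than one logarithm, since the count of biquadratic fields has a non-zero term of relative size $1/\log X$, see \cite{CDO}. To go further we must allow such terms. We say that a normal subgroup $H$ \emph{controls} an element $g\in I(G)$ if
\begin{itemize}
\item for $\zeta_\ell\notin K$: every conjugate of $g$ lies in $H\cdot\Cent_G(g)$;
\item for $\zeta_\ell\in K$: $g$ is central modulo $H$, or $g$ commutes with all its conjugates.
\end{itemize}
Define
\[
b'(G,K):=\max\{b_H : H \text{ fails to control some } g\in I(G)\},
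\]
with $\max\emptyset=-\infty$. A normal subgroup controls its own elements, so $b'(G,K)\le b(G,K)-1$. Theorem \ref{tError} is therefore a consequence of our main result.

\begin{theorem}\label{tMain}
Let $K$ and $G$ be as above, and let $b'$ be an integer with $b'(G,K)\le b'<b(G,K)$. There are a constant $C$ and a real polynomial $P$, of degree $b(G,K)-1$ and with positive leading coefficient, such that
\[
N(X,G,K)=X^{a(G)}P(\log X)+O\left(X^{a(G)}(\log X)^{b'-1}(\log\log X)^C\right).
\]
\end{theorem}

The number of terms obtained can be large. Take $G=C_5\wr C_5$ in its regular representation and $K=\Q$. There are $632$ classes of elements of order $5$, so $b(G,\Q)=158$. A normal subgroup either contains $[G,G]$, and then controls every element, or lies in $[G,[G,G]]$, which contains $28$ such classes. We may thus take $b'=7$, and we get $151$ of the $158$ terms of $P$. For dihedral groups the three classes of involutions give $b(G,K)=3$. A normal subgroup with non-abelian quotient contains at most one of them, which yields the following.

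\begin{corollary}
Let $G$ be dihedral of order $2^k\ge16$, in its regular representation. For every number field $K$ there are constants $c_2>0$, $c_1$ and $C$ with
\[
N(X,G,K)=X^{2/|G|}\left(c_2(\log X)^2+c_1\log X+O\left((\log\log X)^C\right)\right).
\]
\end{corollary}

If every element of $I(G)$ commutes with its conjugates, as in nilpotency class $2$, then $b'(G,K)=-\infty$. In that case we get all of $P$ and save an arbitrary power of $\log X$. One expects the whole polynomial and a power saving for every nilpotent group. We do not prove this, and we do not evaluate the coefficients of $P$.

Our proof compares Koch's presentations \cite{Koch} of pro-$\ell$ Galois groups with random presentations, in the spirit of the heuristics of \cite{BE,LWZB}. The Chebotarev density theorem governs the relations only to first order in each ramified prime, much as link homotopy \cite{Milnor} ignores the knotting of each component. The higher order terms include the spin of a prime \cite{FIMR} and its higher analogues. The main new ingredient, Proposition \ref{pClone}, shows that these terms have no effect on average if the inertia at the prime is controlled by the inertia types that occur frequently. The extensions where this fails produce the error term. We treat the first order terms by averaging over cubes of primes, an idea due to Smith \cite{Smith}, together with the Chebotarev theorem in families of Lemke Oliver and Smith \cite{LOS}. Random choices of places already occur in \cite{KP}, and the cohomology classes in our main term play the role of the Brauer classes of Loughran and Santens \cite{LS}.

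Section \ref{sPrelim} introduces the presentations and Section \ref{sGroup} contains the group theory. In Section \ref{sRandom} we determine how a presentation changes when a prime is added, and in Section \ref{sLocal} we average the local conditions. The analytic input is in Section \ref{sAna}, and Section \ref{sProof} proves Theorem \ref{tMain}.

\section{Preliminaries}\label{sPrelim}
Subgroups of profinite groups are closed and maps are continuous. We write $[f,g]=fgf^{-1}g^{-1}$, $D'=[D,D]$, $\Phi(D)$ for the Frattini subgroup, and $[s]=\{1,\dots,s\}$. The letter $C$ denotes a constant depending only on $G$, $K$ and $b'$, which may change from line to line. The word \emph{bounded} refers to such constants.

A power of $g$ of smaller order has smaller index, so the elements of $I(G)$ have prime order. The group $G$ is the product of its Sylow subgroups, acting on a product of sets of prime power size. Hence $\ind(g)/n\in(0,1)\cap\Z[1/\ell]$ if $g$ has order $\ell$, and only one prime $\ell$ occurs. Write $G=G(\ell)\times G(\ell')$, with $G(\ell)$ the Sylow $\ell$-subgroup, and put $\Delta=\Gal(K(\zeta_\ell)/K)$. No element of $I(G)$ is conjugate to a different power of itself, so $G\times\Delta$ has $b_H$ orbits on $I(G)\cap H$.

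\subsection{Galois groups}
Fix a finite set of places $S$ containing the archimedean places and those dividing $|G|$. We take $S$ so large that $K$ and $K(\zeta_\ell)$ have trivial $S$-class group, and that some surjection $G_K\to G$ is unramified outside $S$. Such a surjection exists by Shafarevich's theorem. For finite $\Sigma\supseteq S$, let $K_\Sigma$ be the maximal pro-$\ell$ extension of $K$ unramified outside $\Sigma$, and let $\cG_\Sigma$ be its Galois group. Let $\cG_v$ be the maximal pro-$\ell$ quotient of $G_{K_v}$. The $\ell$-adic cyclotomic character $\kappa$ is a character of $\cG_\Sigma\times\Delta$. We write $\mu$ for $\Q_\ell/\Z_\ell$ with action through $\kappa$, and also view $\mu$ inside $\mathbb{C}^*$.

We use the following standard consequences of local and global duality, see \cite[Chapters VII, VIII, X]{NSW} and \cite{Labute}.
\begin{itemize}
\item[(G1)] The map $H^i(\cG_\Sigma,\FF_\ell)\to\bigoplus_{v\in\Sigma}H^i(\cG_v,\FF_\ell)$ is injective for $i=1,2$. Adding to $\Sigma$ a prime $p$ with $\Nm p\equiv1\bmod\ell$ raises $\dim H^1$ by one. An $\ell$-primary $\cG_\Sigma$-module has the same cohomology over $\cG_\Sigma$ as over the full Galois group $G_{K,\Sigma}$ unramified outside $\Sigma$, and likewise locally.
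\item[(G2)] If $\zeta_\ell\notin K$, the map in (G1) is bijective for $i=2$, and $\cG_\Sigma$ has cohomological dimension at most $2$. If $\zeta_\ell\in K$, its image for $i=1$ is its own orthogonal complement, $H^3(\cG_\Sigma,\mu)=0$, and the local invariants of a class in $H^2(\cG_\Sigma,\mu)$ sum to zero.
\item[(G3)] On a minimal set of generators, $\cG_v$ has a single relation $r_v$, where $r_v=1$ if $\cG_v$ is free. All Fox derivatives of $r_v$ are killed by $\kappa$.
\end{itemize}

Suppose that $\kappa$ is defined on a pro-$\ell$ group $F$. For $f\in F$ and $x\in\ker\kappa$, put
\[
f*x:=fx^{1/\kappa(f)}f^{-1},\qquad \{f,x\}:=(f*x)x^{-1}.
\]
Then $*$ is an action of $F$ on the set $\ker\kappa$. For a normal subgroup $D\subseteq\ker\kappa$, let $[D]$ be generated by all $\{f,d\}$ with $f\in F$ and $d\in D$. The group $D/[D]$ is dual to $\Hom_F(D,\mu)$.

\begin{lemma}\label{lH3}
Let $A,B\subseteq\ker\kappa$ be normal in $F$. If $F/B$ is free and $H^3(F/AB,\mu)=0$, then $[A]\cap B=[A\cap B]\cdot[A,B]$.
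\end{lemma}

\begin{proof}
It suffices to extend to $\Hom_F(A,\mu)$ every $h\in\Hom_F(A\cap B,\mu)$ that kills $[A,B]$. As $AB/B$ is free, $h$ extends to a homomorphism $h_1:A\to\mu$. The cocycle $f\mapsto fh_1-h_1$ takes values in $\Hom(AB/B,\mu)$ and vanishes on $AB$. Since $F/B$ is free, we have $H^1(F/AB,\Hom(AB/B,\mu))\cong H^3(F/AB,\mu)=0$. So $h_1$ can be chosen invariant.
\end{proof}

\subsection{Data and presentations}
Fix a finite set $T\supseteq S$ and minimal generators of each $\cG_v$ with $v\in T$. By (G1) we can label these $\sigma_1,\dots,\sigma_t,\tau_1,\dots,\tau_s$ so that the $\sigma_i$ minimally generate $\cG_T$. Note that $s+t\le C|T|$.

For a finite ordered set $\cP$, let $F=F_\cP$ be the free pro-$\ell$ group on the $\sigma_i$ and on letters $x_p$ for $p\in\cP$. We define $\kappa$ on $F$ by its values on the $\sigma_i$ and by $\kappa(x_p)=1$. For $J\subseteq\cP$, let $\epsilon_J$ be the retraction that kills the $x_p$ with $p\in J$. We put
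\[
M_J:=\ker\epsilon_J,\qquad M:=M_\cP,\qquad B_J:=M\cap\bigcap_{p\in J}M_p,\qquad \Lambda:=\Z_\ell[[F]].
\]
For a group $D$, write $D^\bullet$ for the group of tuples in $D$ indexed by $[s]\sqcup\cP$.

A \emph{datum} on $\cP$ is an element $\rho=(\rho_i)\in F^\bullet$. We also write $z_j=\rho_j$ for $j\in[s]$ and $y_p=\rho_p$ for $p\in\cP$. The restriction $\rho|_J$ is the datum on $J$ obtained by applying $\epsilon_{\cP-J}$ and dropping the $y_p$ with $p\notin J$. For $v\in T$, let $r_v(\rho)$ be the word $r_v$ with $z_j$ substituted for $\tau_j$. For $p\in\cP$, put $r_p(\rho)=\{y_p,x_p\}$.

Now let $\cP$ consist of primes outside $T$ with $\Nm p\equiv1\bmod\ell$, and put $\Sigma=T\cup\cP$. A \emph{presentation} on $\cP$ consists of
\begin{itemize}
\item maps $\cG_v\to\cG_\Sigma$ for $v\in\Sigma$, induced by embeddings $\overline K\to\overline{K}_v$, and a generator $x_p$ of inertia in $\cG_p$ for each $p\in\cP$; these define a surjection $F\to\cG_\Sigma$;
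\item a datum $\rho$ such that $z_j$ maps to $\tau_j$ and $y_p$ maps to a Frobenius element of $\cG_p$.
\end{itemize}
By (G1), the kernel $R$ of $F\to\cG_\Sigma$ lies in $\Phi(F)$ and is normally generated by the $r_v(\rho)$ with $v\in\Sigma$. Presentations restrict to presentations.

If $\zeta_\ell\in K$, evaluation at $r_v$ is an injection $H^2(\cG_v,\mu)\to\mu$. We normalize it to be the local invariant, by replacing $r_v$ with a power if $v\in T$, and $x_p$ with a power if $v=p\in\cP$. The \emph{defect} of a datum is
\[
r(\rho):=\prod_{v\in T}r_v(\rho)\prod_{p\in\cP}r_p(\rho)\ \text{ if }\zeta_\ell\in K,\qquad r(\rho):=1\ \text{ if }\zeta_\ell\notin K.
\]
We call $\rho$ \emph{exact} if $r(\rho)=1$. Exactness is our way of encoding the reciprocity law. In the next two lemmas we assume that $\zeta_\ell\in K$ and that $\rho|_\emptyset$ belongs to a presentation.

\begin{lemma}\label{lFox}
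$(a)$ Every presentation satisfies $r(\rho)\in[R]$.

$(b)$ The right $\Lambda$-module $\mathcal I=\ker(\kappa:\Lambda\to\Z_\ell)$ has a basis $(d_i)$, depending on $\rho$, such that $r(u\rho)r(\rho)^{-1}=\sum_i d_iu_i$ in $D/D'$ for all normal $D\subseteq\ker\kappa$ and all $u\in D^\bullet$.
\end{lemma}

\begin{proof}
An element of $\Hom_F(R,\mu)$ sends $r(\rho)$ to the sum of the local invariants of its transgression. This sum is zero, which proves $(a)$.

For $(b)$, let $d_i$ be the Fox derivative of $r$ with respect to $\rho_i$. It lies in $\mathcal I$ by (G3). The module $\mathcal I$ is free on the elements $f-\kappa(f)$, with $f$ in a basis of $F$. So it suffices that the linear terms of the $d_i$ modulo $\ell$ form a basis of $F/\Phi(F)$. The linear term of $d_p$ is $-x_p$, so we may assume $\cP=\emptyset$.

The quadratic term of $r_v$ represents the local cup product \cite[Proposition 3.9.13]{NSW}. Hence, up to sign, the linear term of $d_j$ is the functional on $H^1(\cG_T,\FF_\ell)$ given by pairing with the local character dual to $\tau_j$. These local characters are a basis of a complement of $H^1(\cG_T,\FF_\ell)$ in $\bigoplus_vH^1(\cG_v,\FF_\ell)$. Now apply (G2).
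\end{proof}

\begin{lemma}\label{lHaar}
Let $D\subseteq M$ be normal in $F$, or let $\cP=\emptyset$ and $D=R$. If $u$ is Haar distributed in $D^\bullet$, then $r(\rho u)$ is Haar distributed in $[D]r(\rho)$.
\end{lemma}

\begin{proof}
Put $D_1=D$ and $D_{k+1}=[D_k,F]D_k^\ell$. The defect stays in $[D]r(\rho)$ by Lemma \ref{lFox}. We first work modulo $[D_2]$. There $F$ acts on $D_2\supseteq[D]$ through $\kappa$, so $\{f,d\}^\ell=\{f,d^\ell\}=1$. Thus $[D]$ is central of exponent $\ell$, and $f\mapsto\{f,d\}$ is a homomorphism. It kills $\Phi(F)$, so $D'\subseteq[D,M]$.

By Lemma \ref{lFox}, the defect is Haar distributed modulo $[D,M]$. Multiplying $y_p$ by $d\in D$ multiplies the defect by the central element $[d,x_p]$, and these elements generate $[D,M]$. This proves the lemma modulo $[D_2]$. The same argument applies to each $D_k$. Writing $u$ as a product of independent Haar elements of $D_1^\bullet,\dots,D_k^\bullet$ gives the lemma modulo $[D_{k+1}]$ for every $k$.
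\end{proof}

Taking $D=R$, we see that there is an exact presentation $\rho^0=(z_j^0)$ on $\emptyset$. We fix one for each $T$, whether or not $\zeta_\ell\in K$. \emph{From now on all data and presentations restrict to $\rho^0$.}

\section{Some group theory}\label{sGroup}
If $\zeta_\ell\notin K$, every datum is exact. In that case every step below that corrects a datum to an exact one is to be omitted.

\subsection{Exact data}
Let $D\subseteq M$ be normal in $F$. Two data are \emph{congruent modulo $D$} if their elements $z_j$ and $y_p*x_p$ are congruent modulo $D$. They \emph{agree} if these elements are equal, which means that they differ only by substitutions $y_p\mapsto y_px_p^k$. The congruence class of $\rho$ is $\rho U(D)$, where
\[
U(D):=D^s\times\prod_{p\in\cP}\{u\in F:\{u,x_p\}\in D\}.
\]
A group $U=D^s\times\prod_pU_p$ is \emph{admissible} if $D^\bullet\subseteq U\subseteq U(D)$. Intersections of admissible groups are admissible. Let $\partial U$ be generated by $[D]$ and all $\{u,x_p\}$ with $u\in U_p$. It lies between $[D]$ and $D$, so it is normal in $F$. We call $U$ \emph{$J$-stable} if $\epsilon_J$ maps $D$, and each $U_q$ with $q\notin J$, into itself. If $\epsilon_J(D)\subseteq D$, then $D^\bullet$ and $U(D)$ are $J$-stable.

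\begin{lemma}\label{lAdm}
Let $\zeta_\ell\in K$ and let $U$ be admissible.

$(a)$ If $u$ is Haar distributed in $U$, then $r(\rho u)$ is Haar distributed in $\partial U\cdot r(\rho)$. In particular, $\rho U$ contains an exact datum if and only if $r(\rho)\in\partial U$.

$(b)$ If $U$ is $J$-stable, then $\partial U\cap M_J=\partial(U\cap U(M_J))$.

$(c)$ If $\rho$ and $\rho u$ are exact and $u\in M^\bullet$, then $\rho u\equiv\rho\bmod M'$.
\end{lemma}

\begin{proof}
The map $u\mapsto\{u,x_p\}$ is a homomorphism $U_p\to D/[D]$. Modulo $[D]$, replacing $y_p$ by $y_pu$ multiplies the defect by $\{u,x_p\}$. So $(a)$ follows from Lemma \ref{lHaar}.

For $(b)$, write $\epsilon=\epsilon_J$ and work modulo $Q=\partial(U\cap U(M_J))$. This group contains $[D\cap M_J]$, $[D,M_J]$, and all $\{u,x_q\}$ with $q\in J$ and $u\in U_q$. For $d\in D$ we have $d\,\epsilon(d)^{-1}\in D\cap M_J$, so $\{f,d\}\equiv\{\epsilon f,\epsilon d\}$. For $q\notin J$ and $u\in U_q$ we have $u\,\epsilon(u)^{-1}\in U_q\cap M_J$, so $\{u,x_q\}\equiv\{\epsilon u,x_q\}$. Hence the inclusion and $\epsilon$ induce the same map $\partial U\to F/Q$, which gives $(b)$.

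In $(c)$, Lemma \ref{lFox} gives $\sum_{j\le s}d_j(z_ju_jz_j^{-1})=0$ in the free $\Z_\ell[[F_\emptyset]]$-module $M/M'$. Lemma \ref{lFox} for $\rho^0$ then forces $u_j\in M'$ for all $j\in[s]$.
\end{proof}

A \emph{complex} is a collection $\cK$ of subsets of $\cP$ that is closed under taking subsets.

\begin{lemma}\label{lExt}
Let $D\subseteq M$ be normal in $F$ and mapped into itself by all $\epsilon_J$. Let $\rho$ be exact. Let $(\rho_J^*)_{J\in\cK}$ be a compatible family of exact data with $\rho^*_J\equiv\rho|_J\bmod D$. Then some exact datum congruent to $\rho$ modulo $D$ agrees with $\rho_J^*$ on every $J\in\cK$.
\end{lemma}

\begin{proof}
We treat the sets $J$ in order of size. Suppose that $\rho$ agrees with $\rho^*_J$ on the proper subsets of $J$. Then $\rho_J^*=\rho|_J\,u$ with $u\in U(D\cap B_J)$, and we extend $u$ to $\cP$ by trivial entries. The defect of $\rho u$ lies in $\partial U(D\cap B_J)\cap M_{\cP-J}$. By Lemma \ref{lAdm} we can correct $\rho u$ modulo $D\cap B_J\cap M_{\cP-J}$. The result agrees with $\rho_J^*$ on $J$, and with $\rho$ on every set not containing $J$.
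\end{proof}

Let $W$ be a function of exact data modulo $V$, where $V\subseteq M$ has finite index and is normal in $F$. Let $\rho$ be exact and $U$ admissible. Choose an admissible $U_1\subseteq U$ of finite index such that $W$ is constant on the exact data in each coset of $U_1$ in $\rho U$. We define $\Av_UW(\rho)$ to be the mean of $W$ over those cosets that contain an exact datum.

This does not depend on $U_1$. Indeed, let $U_2\subseteq U_1$ be admissible of finite index. By Lemma \ref{lAdm}$(a)$, each such coset of $U_1$ contains equally many such cosets of $U_2$. The choice $U_1=U\cap U(V)$ shows that \emph{$\Av_UW(\rho)$ is the mean of $W$ over the classes modulo $V$ of the exact data in $\rho U$}. If $W$ is defined on all data modulo $V$ and $U_1\subseteq U(V)$, then
\begin{equation}\label{eAv}
\Av_UW(\rho)=[\partial U:\partial U_1]\cdot\EE_{u\in U}\left(W(\rho u)\mathbf 1_{r(\rho u)\in\partial U_1}\right)
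\end{equation}
for $\zeta_\ell\in K$, while $\Av_UW(\rho)=\EE_{u\in U}W(\rho u)$ for $\zeta_\ell\notin K$.

\subsection{Removing the higher order terms}
Let $F=F^\flat*\langle x_1,x_2,x_3\rangle$ be a free pro-$\ell$ group. Let $\Gamma$ be the normal closure of $x$ in $F^\flat*\langle x\rangle$. Write $m\mapsto m_i$ for the embedding of $\Gamma$ in $F$ given by $x\mapsto x_i$, and $\Gamma_i$ for its image. We define $\pi_0,\dots,\pi_3:F\to F^\flat*\langle x\rangle$, all the identity on $F^\flat$. The map $\pi_0$ sends all three $x_i$ to $x$. For $i\ge1$, the map $\pi_i$ sends $x_i$ to $x$ and kills the other two.

\begin{lemma}\label{lThree}
The group $\bigcap_{i=0}^3\ker\pi_i$ is normally generated by the elements $[x_j,x_i]$ and $[m_jm_k^{-1},x_i]$, where $m\in\Gamma$ and $\{i,j,k\}=\{1,2,3\}$.
\end{lemma}

\begin{proof}
These elements lie in all four kernels, and we work modulo their normal closure. The kernel of $\pi_0$ on $\langle\Gamma_j,\Gamma_k\rangle$ is generated by the $m_jm_k^{-1}$, so it commutes with $\Gamma_i$. Hence, for $\gamma\in\langle\Gamma_j,\Gamma_k\rangle$, the commutator $[m_i,\gamma]$ depends only on $i$, $m$ and $\pi_0(\gamma)$. It follows that $m\wedge n:=[m_i,n_j]$ is independent of $i\ne j$. Writing ${}^am=ama^{-1}$, we also get
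\[
{}^{a_i}(m\wedge n)=[({}^am)_i,{}^{a_k}n_j]={}^am\wedge{}^an .
\]
So the $m\wedge n$ generate a normal subgroup $Q$, which is the kernel of $(\pi_1,\pi_2,\pi_3)$. The commutator identities give
\[
am\wedge n=({}^am\wedge{}^an)(a\wedge n),\qquad m\wedge an=(m\wedge a)({}^am\wedge{}^an),\qquad (m\wedge n)(n\wedge m)=1.
\]
The element $m\wedge m$ lies in $\ker\pi_0$ and in each $\langle\Gamma_j,\Gamma_k\rangle$, so it commutes with every $\Gamma_i$. The identities then show that $m\mapsto m\wedge m$ is a homomorphism. It kills the $F^\flat$-conjugates of $x$, so it is trivial.

Therefore $Q$ is a quotient of the non-abelian exterior square $\Gamma\wedge\Gamma$. The kernel of the commutator map on an exterior square is the Schur multiplier \cite{Miller,BL}. Passing to the limit over the finite quotients of $\Gamma$, the kernel of $\Gamma\wedge\Gamma\to\Gamma'$ is $H_2(\Gamma,\Z_\ell)$, which vanishes since $\Gamma$ is free. So $\pi_0$ is injective on $Q$.
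\end{proof}

A \emph{colouring} of $\cP$ is a surjection $\phi:F\to G(\ell)$ with $g_p:=\phi(x_p)\in I(G)$ for all $p$. The \emph{type} of $p$ is the conjugacy class of $\langle g_p\rangle$. Let $\nu$ be the nilpotency class of $G$. We call $p$ \emph{common} if at least $\nu+3$ elements of $\cP$ have its type, and \emph{rare} otherwise. Let $\cA$ be the set of common elements, so $|\cP-\cA|$ is bounded. Put
\[
H_\cA:=\phi(M_\cA),\qquad D_\phi:=M\cap\ker\phi .
\]
We call $\phi$ \emph{good} if $H_\cA$ controls every $g_p$. This depends only on the types.

\begin{proposition}\label{pClone}
Let $\phi$ be a colouring and let $\rho,\rho^*$ be exact. In each of the following cases there is an exact datum, congruent to $\rho$ modulo $D_\phi$, that agrees with $\rho^*$ on all singletons and on the further sets indicated.
\begin{itemize}
\item[$(a)$] We have $p\in J$ and $\rho\equiv\rho^*\bmod M_p'\cap B_J$. Moreover, either $p\in\cA$ and $|J\cap\cA|\le\nu$, or $J\cap\cA=\emptyset$ and $H_\cA$ controls $g_p$. The further sets are all $J_1$ with $|J_1\cap\cA|\le|J\cap\cA|$.
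\item[$(b)$] We have $\rho\equiv\rho^*\bmod M_\cA\cap M'$. The further set is $\cP-\cA$.
\item[$(c)$] We have $\rho\equiv\rho^*\bmod M'$, and $\phi$ is good. There are no further sets.
\end{itemize}
\end{proposition}

\begin{proof}
In case $(a)$ write $\rho^*=\rho u$. We may assume that $x_q$ has exponent sum zero in $u_q$ for all $q\in\cP$. We use that $x_q$ generates its own centralizer in a free group, and that $x_q-1$ acts injectively on $M_p/M_p'$ for $q\ne p$. This gives
\[
u_p\in M_p,\qquad u_i\in M_p'\ \text{ for } i\ne p,\qquad \epsilon_q(u_i)=1\ \text{ for } q\in J,\ i\ne q.
\]

\emph{Case $(a)$ with $p$ common.} Put $p_1=p$ and $J_0=(J\cap\cA)-\{p\}$. Choose $p_2,p_3\notin J$ of the same type as $p$. Every type still occurs outside $J_0\cup\{p_1,p_2,p_3\}$. So the images of the remaining generators of $F$ generate $G(\ell)$ modulo its Frattini subgroup, and hence generate $G(\ell)$. Conjugating suitable generators of $\langle x_{p_2}\rangle$ and $\langle x_{p_3}\rangle$ by words in these, we obtain $x_2,x_3$ with $\phi(x_2)=\phi(x_3)=g_p$. With $x_1=x_p$ we are in the setting of Lemma \ref{lThree}. We have $\ker\pi_0\subseteq D_\phi$ and $\ker\pi_i=M_{\{p_j,p_k\}}$, and all four maps commute with $\epsilon_q$ for $q\in J_0$.

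We claim that there is $\tilde u\in(\ker\pi_0)^\bullet$ with $\pi_1(\tilde u)=\pi_1(u)$, and with $\pi_2(\tilde u_i)=\pi_3(\tilde u_i)=1$ for $i\ne p$. For $i=p$ take $m_1m_2^{-1}$ with $m=\pi_1(u_p)$. For $i\neq p$ we have $\pi_1(u_i)\in\Gamma'$, and $[m_1m_2^{-1},n_1n_3^{-1}]$ is killed by $\pi_0,\pi_2,\pi_3$ and sent to $[m,n]$ by $\pi_1$. This proves the claim. Replacing $\tilde u_i$ by $\tilde u_i\epsilon_q(\tilde u_i)^{-1}$ for each $q\in J_0-\{i\}$ in turn, we may also assume $\epsilon_q(\tilde u_i)=1$ for these $q$.

Now $\rho\tilde u$ is congruent to $\rho$ modulo $\ker\pi_0$. It is congruent to $\rho^*$ modulo $\ker\pi_i$ for $i\geq 1$, and modulo $M_q$ for $q\in J_0$. So its defect lies in $D\cap B_{J_0}$, where $D=\bigcap_i\ker\pi_i$. An element of $M$ that commutes with $x_{p_i}$ modulo $D$ does so modulo $\partial U(D)$. Hence Lemma \ref{lThree} gives $\partial U(D)=D$. By Lemma \ref{lAdm} we can correct $\rho\tilde u$ modulo $D\cap B_{J_0}$, and this preserves all the congruences above. A set $J_1$ with $|J_1\cap\cA|\le|J\cap\cA|$ either misses an element of $J_0$ or contains at most one $p_i$. So the corrected datum agrees with $\rho^*$ on $J_1$. The singletons are among these sets.

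\emph{Case $(b)$.} For $p\in\cA$, the restrictions of $\rho$ and $\rho^*$ to $\{p\}$ are congruent modulo $M_p'$. By Lemma \ref{lExt}, some exact datum congruent to $\rho$ modulo $M_p'$ agrees with $\rho^*$ on $\{p\}$. Apply the previous case to this datum with $J=\{p\}$. This changes $\rho$ modulo $D_\phi$ so that it agrees with $\rho^*$ on $\{p\}$, without affecting $\cP-\cA$ or the other singletons. Do this for each $p\in\cA$.

\emph{Case $(a)$ with $p$ rare.} By $(b)$, it suffices to find an exact datum congruent to $\rho$ modulo $D_\phi$ and to $\rho^*$ modulo $M_\cA\cap M'$. Put $g=g_p$ and $H_g=\phi(M_p)$.

Suppose that $\zeta_\ell\notin K$. Then $H_g\subseteq H_\cA\Cent_G(g)$, which implies $H_g'\subseteq[H_\cA,H_g]$. Choose $\tilde u_p\in u_pM_\cA$ with $\phi(\tilde u_p)\in\Cent_G(g)$, and $\tilde u_i\in u_i[M_\cA,M_p]\cap\ker\phi$ for $i\ne p$. Then $\rho\tilde u$ works.

Suppose that $\zeta_\ell\in K$. If $g$ commutes with its conjugates, then $M_p'\subseteq D_\phi$ and $\rho^*$ works. Otherwise $\phi([M_p,F])\subseteq H_\cA$. Put $B=M_\cA$ and $A=[M_p,F]B\cap\ker\phi$. Then $AB=[M_p,F]B$, so $F/AB$ is the product of $\Z_\ell$ and a free group, and Lemma \ref{lH3} applies. All $u_i$ lie in $[M_p,F]$, so there is $\tilde u\in A^\bullet$ congruent to $u$ modulo $B$. Then
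\[
r(\rho\tilde u)\in[A]\cap B=[A\cap B]\cdot[A,B]=\partial U,
\]
where $U$ has the factor $A$ at each $q\in\cA$ and the factor $A\cap B$ elsewhere. An exact datum in $\rho\tilde uU$ is congruent to $\rho^*$ modulo $B$ and lies in $\rho A^\bullet$. By Lemma \ref{lAdm}$(c)$ it has the required properties.

\emph{Case $(c)$.} Repeat the proof of $(b)$ for all $p\in\cP$, using both cases of $(a)$.
\end{proof}

\section{Random presentations}\label{sRandom}
Let $\rho$ be exact on $\cP$, keep the notation $F$ and $\Lambda$ for $\cP$, and adjoin a new last element $p$. The group $M_p/M_p'$ is the free $\Lambda$-module on $x_p$. Let $\rho^+$ be a datum on $\cP\cup\{p\}$ extending $\rho$. Its \emph{linear part} at $p$ is the pair $(\mathbf a,y)$, where $a_i\in\Lambda$ is the class of $\rho_i^+\epsilon_p(\rho_i^+)^{-1}$ and $y=\epsilon_p(y_p)$. Together with $\rho$, it determines $\rho^+$ modulo $M_p'$.

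We make $\Lambda^\bullet\times(F\times\Delta)$ into a group by
\[
(\mathbf a_1,y_1)(\mathbf a_2,y_2)=(\kappa(y_2)^{-1}\mathbf a_1y_2+\mathbf a_2,\ y_1y_2),
\]
where $\Delta$ acts only through $\kappa$. We now define groups $\widehat F_\cP$ and $\widehat\cG_\Sigma$.
\begin{itemize}
\item Let $\zeta_\ell\in K$. By Lemma \ref{lFox}, the linear part of an exact datum satisfies $\sum d_ia_i=1-\kappa(y)^{-1}y$, so $y$ determines $\mathbf a$. We identify the linear part with $y$, and put $\widehat F_\cP=F$ and $\widehat\cG_\Sigma=\cG_\Sigma$.
\item Let $\zeta_\ell\notin K$. Then $\widehat F_\cP$ is the whole group above. Take the largest abelian pro-$\ell$ extension of $K_\Sigma(\zeta_\ell)$, unramified outside $\Sigma$, on whose Galois group $\cX$ the group $\Delta$ acts through $\kappa$. Its Galois group over $K$ is $\widehat\cG_\Sigma=\cX\rtimes(\cG_\Sigma\times\Delta)$. The complement is the centralizer of a lift of $\Delta$, which we fix compatibly for all $\Sigma$.
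\end{itemize}
For $J\subseteq\cP$, the group $\widehat F_J$ is a retract of $\widehat F_\cP$ in the evident way. The group $\widehat\cG_{T\cup J}$ is the largest quotient of $\widehat\cG_{T\cup\cP}$ unramified on $\cP-J$.

\begin{proposition}\label{pAdd}
An exact presentation $\rho$ on $\cP$ determines a surjection $\varpi_\cP:\widehat F_\cP\to\widehat\cG_\Sigma$, where $\Sigma=T\cup\cP$, with the following properties.

$(a)$ The maps $\varpi$ commute with restriction, and $\ker\varpi_\cP$ maps onto $\ker\varpi_J$ for $J\subseteq\cP$.

$(b)$ Let $p\notin\Sigma$ with $\Nm p\equiv1\bmod\ell$. Every preimage of a Frobenius element at $p$ is the linear part of an exact presentation on $\cP\cup\{p\}$ extending $\rho$.
\end{proposition}

\begin{proof}
Let $\zeta_\ell\in K$. We take the given map $F\to\cG_\Sigma$, and $(a)$ is clear. Let $y$ map to a Frobenius element. As $M_p$ maps onto the kernel of $\cG_{\Sigma\cup\{p\}}\to\cG_\Sigma$, there is a presentation $\rho^+$ extending $\rho$ with $\epsilon_p(y_p)=y$. Let $R^+$ be its group of relations. By Lemmas \ref{lFox}$(a)$ and \ref{lH3},
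\[
r(\rho^+)\in[R^+]\cap M_p=[R^+\cap M_p]\cdot[R^+,M_p].
\]
Modulo $[R^+\cap M_p]$, each map $\gamma\mapsto[\gamma,r_v(\rho^+)]$ is a homomorphism on $M_p$, and the images for $v\in\Sigma$ generate $[R^+,M_p]$. So there are $\gamma_v\in M_p$ such that conjugating each $r_v(\rho^+)$ by $\gamma_v$ moves the defect into $[R^+\cap M_p]$. Conjugate the map from $\cG_v$, and all generators and entries belonging to $v$, by $\gamma_v$. This replaces the basis of the free group by another basis and changes nothing modulo $M_p$. Lemma \ref{lHaar} with $D=R^+\cap M_p$ now gives $(b)$.

Let $\zeta_\ell\notin K$, write $\cG=\cG_\Sigma$, and let $A$ be a compact $\Z_\ell[[\cG]]$-module. A \emph{marked extension} is an extension of $\cG$ by $A$ together with lifts of all the maps $\cG_v\to\cG$, $v\in\Sigma$. The lifts of the $\sigma_i$ and $x_q$ define a map from $F$ to the extension. The lift of the $i$-th remaining local generator is then $a_i$ times the image of $\rho_i$, with $a_i\in A$.

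This is a bijection from isomorphism classes of marked extensions to $A^\bullet$. The inverse sends $\mathbf a$ to the quotient of $A\rtimes F$ by the relations $r_v(\mathbf a\rho)$. Here $A$ injects into the quotient, because by (G2) the module $R/R'$ is free on the non-trivial $r_v(\rho)$.

Up to conjugating each lift by an element of $A$, marked extensions are classified by the relative cohomology group $H^2(\cG,\{\cG_v\};A)$. By global duality \cite[II.3]{Milne}, this group is dual to
\[
H^1(G_{K,\Sigma},A^*)=\Hom_\cG(\cX,A^*),\qquad A^*=\Hom(A,\mu).
\]
The equality holds because $\Delta$ acts on $A^*$ by a non-trivial character. So the relative group is $\cX\otimes_\Lambda A$, where $\gamma$ acts on $\cX$ on the right by $\xi\mapsto(\gamma^{-1}\xi\gamma)^{\kappa(\gamma)}$. The surjection $A^\bullet\to\cX\otimes_\Lambda A$ is natural in $A$, so it comes from a surjection of right modules $\delta:\Lambda^\bullet\to\cX$. Put $\varpi_\cP(\mathbf a,y)=\bar y\,\delta(\mathbf a)$, where $\bar y$ is the image of $y$ in $\cG\times\Delta$.

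For a $\cG_{T\cup J}$-module, restriction to $J$ divides a marked extension by the lifts of the $x_q$ with $q\notin J$. This is dual to inflation, so $\varpi$ commutes with restriction. The kernel of $\delta$ consists of the tuples that arise, over $\Z_\ell[[\cG]]$, from the split extension by conjugating its lifts. The conjugating elements can be lifted from $J$ to $\cP$, and so can the relations. This proves $(a)$.

For $(b)$, choose the place above $p$ so that its Frobenius element is $\varpi_\cP(\mathbf a,y)$. Let $\mathcal M$ be the kernel of $\cG_{\Sigma\cup\{p\}}\to\cG$ and take $A=\mathcal M/\mathcal M'$. The extension $\cG_{\Sigma\cup\{p\}}/\mathcal M'$ splits over $G_{K,\Sigma\cup\{p\}}$, and we mark it by the restrictions of this splitting. By the reciprocity law, its pairing with $h\in H^1(G_{K,\Sigma},A^*)$ is, up to sign, the local pairing at $p$ of $h$ with the ramified part of the splitting. For a suitable generator $x_p$ of tame inertia, this equals $h(\mathrm{Frob}_p)(x_p)$.

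So the extension has class $\delta(\mathbf a)\otimes x_p$. After conjugating the maps from the $\cG_v$, $v\in\Sigma$, by elements of $\mathcal M$, it therefore corresponds to the tuple $(a_ix_p)_i$. As $M_p$ maps onto $\mathcal M$ and $M_p'$ onto $\mathcal M'$, we can now choose $\rho^+$ with linear part $(\mathbf a,y)$.
\end{proof}

We construct a \emph{random presentation} on an ordered set of primes by adding the primes one at a time. For each new prime $p$, choose a Haar random conjugate of $\mathrm{Frob}_p$ and then a Haar random preimage under $\varpi$. Take, measurably, an exact extension with that linear part. Let $J$ be any set of earlier primes. By Proposition \ref{pAdd}$(a)$, conditionally on all earlier choices,
\begin{equation}\label{eLaw}
\text{the linear part of $\rho|_{J\cup\{p\}}$ is a Haar $\varpi_J$-preimage of a Haar conjugate of $\mathrm{Frob}_p$.}
\end{equation}

\section{The local conditions on average}\label{sLocal}
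Fix homomorphisms $\alpha=(\alpha_v:\cG_v\to G(\ell))_{v\in T}$. We only consider colourings with $\phi(\sigma_i)=\alpha(\sigma_i)$, and write $\phi_0$ for their common restriction to $F_\emptyset$. Let $W_\phi(\rho)$ be the indicator function of the conditions
\[
\phi(z_j)=\alpha(\tau_j)\ \text{ for all } j\in[s],\qquad \phi(y_p*x_p)=g_p\ \text{ for all } p\in\cP.
\]
It depends only on $\rho$ modulo $D_\phi$. If $\rho$ is a presentation, then $W_\phi(\rho)=1$ exactly when $\phi$ factors through $\cG_{T\cup\cP}$ and restricts to $\alpha$. We will compare $W_\phi$ with
\[
\overline W_\phi:=\Av_{U(M')}W_\phi\qquad\text{and}\qquad\widetilde W_\phi:=\Av_{U(M_\cA\cap M')}W_\phi .
\]

\subsection{A decomposition}
Fix $\phi$. For a complex $\cK$, put $D_\cK=\bigcap_{J\in\cK}M_{\cP-J}$ and $W_\cK=\Av_{U(D_\cK)}W_\phi$. This is the average over the exact data that agree with $\rho$ on $\cK$. Put $V_0=\bigcap_{J\subseteq\cP}\ker(\phi\circ\epsilon_J)$ and $V=V_0\cap M$, and give the finite set of exact data modulo $V$ the uniform measure. By Lemma \ref{lExt}, $W_\cK$ is the conditional expectation of $W_\phi$ given the classes modulo $V$ of the $\rho|_J$ with $J\in\cK$.

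We define a chain of complexes. It starts with all sets having at most $\nu$ common elements. We then remove the sets $J$ with $|J|\ge2$ one at a time, in decreasing order of $|J\cap\cA|$ and, in case of a tie, of $|J|$. If $\phi$ is not good, we stop once all those meeting $\cA$ have been removed.

For the first complex, the Magnus expansion shows that $D_\cK$ lies in the $(\nu+1)$-th term of the lower central series. So $W_\cK=W_\phi$ there. Once the sets meeting $\cA$ have been removed, we have $W_\cK=\widetilde W_\phi$, because by Proposition \ref{pClone}$(b)$ both averages run over the same classes modulo $D_\phi$. Likewise, if $\phi$ is good, Proposition \ref{pClone}$(c)$ gives $W_\cK=\overline W_\phi$ at the end.

\begin{proposition}\label{pStep}
Suppose that the rare elements of $\cP$ precede the common ones. Consider a step from $\cK$ to $\cK^-=\cK-\{J\}$. Let $p$ be the last element of $J$ and put $J^-=J-\{p\}$. Let $\xi(\rho)$ list the classes modulo $V$ of the restrictions of $\rho$ to the sets in $\cK^-$. Then there are functions $f_\xi$ with $|f_\xi|\le1$ such that
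\[
W_\cK(\rho)-W_{\cK^-}(\rho)=f_{\xi(\rho)}(\rho|_{J^-},\lambda)
\]
for all exact $\rho$, where $\lambda\in\widehat F_{J^-}$ is the linear part of $\rho|_J$ at $p$. As a function of $\lambda$, each $f_\xi$
\begin{itemize}
\item[$(i)$] factors through a quotient of order at most $C^{|T|}$ that has an elementary abelian normal $\ell$-subgroup of bounded index;
\item[$(ii)$] has mean zero on every coset of $\widehat B:=\bigcap_{q\in J^-}\ker(\widehat F_{J^-}\to\widehat F_{J^--\{q\}})$.
\end{itemize}
\end{proposition}

\begin{proof}
We first claim that $W_\cK(\rho)=W_\cK(\rho^*)$ if $\rho\equiv\rho^*\bmod M_p'\cap B_J$. Take an exact datum agreeing with $\rho$ on $\cK$. By Lemma \ref{lExt} it is congruent modulo $M_p'\cap B_J$ to an exact datum agreeing with $\rho^*$ on $\cK$. By Proposition \ref{pClone}$(a)$ it is then congruent to such a datum modulo $D_\phi$. By symmetry, both averages run over the same classes, which proves the claim.

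Now let $\rho,\rho^*$ give the same triple $(\xi,\rho|_{J^-},\lambda)$. They are congruent modulo $M_p'$ on $J$, and modulo $V\cap M_p'$ on the proper subsets of $J$. By Lemma \ref{lExt} we can change $\rho^*|_J$ modulo $V\cap M_p'$ so that it agrees with $\rho$ on these subsets. We can then extend it to an exact datum congruent to $\rho$ modulo $M_p'\cap B_J$. The result is congruent to $\rho^*$ modulo $V$ on $\cK$, so the claim gives $W_\cK(\rho)=W_\cK(\rho^*)$. Thus $f_\xi$ is well defined on the triples that occur. We set it equal to zero on all others.

The group $V_1=V_0\cap F_{J^-}$ has bounded index in $F_{J^-}$. Note that $x_p^\ell$, and $\{u,x_p\}$ for $u\in V_0$, lie in $D:=V\cap M_p$. If $\zeta_\ell\notin K$, it follows that $f_\xi$ factors through $\FF_\ell[Q]^\bullet\rtimes(Q\times\Delta)$ with $Q=F_{J^-}/V_1$. If $\zeta_\ell\in K$, consider the homomorphism $u\mapsto\{u,x_p\}$ from $V_1$ to $D/[D]$. It kills $\Phi(V_1)$, because $\{u,x_p\}^\ell\equiv\{u,x_p^\ell\}\equiv1$. So after multiplying $y_p$ by an element of $\Phi(V_1)$, we can restore exactness within $D^\bullet$. Hence $f_\xi$ factors through $F_{J^-}/\Phi(V_1)$. This proves $(i)$.

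For $(ii)$ we may assume that the coset contains a $\lambda$ whose triple comes from an exact $\rho$. Put $U=U(D_{\cK^-})$. On the exact data in $\rho U$, the first two entries of the triple are constant and the linear part lies in $\lambda\widehat B$. As $\Av_U(W_\cK-W_{\cK^-})=0$, it suffices to show that the linear part is equidistributed in $\lambda\widehat B$.

If $\zeta_\ell\notin K$, the entries vary independently over cosets. They reach all of $\lambda\widehat B$, since $U\supseteq U(B_J)$ and the operations $u\mapsto u\,\epsilon_q(u)^{-1}$ turn arbitrary lifts into lifts in $U(B_J)$.

If $\zeta_\ell\in K$, we compute $\Av_U$ with the admissible subgroup of those $u\in U$ for which $\epsilon_{\cP-J^-}(u_p)\in\Phi(V_1)$. We must show that each of its cosets contains an exact datum. Multiplying $y_p$ by an element of $\widehat B$ gives a defect in $[M_p]\cap B_J$. By Lemma \ref{lAdm} this can be corrected within $M_p^\bullet\cap U(B_J)$, which does not change $\epsilon_p(y_p)$.
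\end{proof}

\subsection{Evaluating the averages}
Write $\lambda_p\in\widehat F_\emptyset$ for the linear part of $\rho|_{\{p\}}$, and put $b=b(G,K)$.

\begin{proposition}\label{pModel}
There are finitely many characters $\theta$ of representations of $\widehat F_\emptyset$, of bounded dimension and bounded image, and numbers $c_\theta$ with $\sum|c_\theta|\le C^{|T|}$, such that
\[
\sum_\phi\overline W_\phi(\rho)=\sum_\theta c_\theta\prod_{p\in\cP}\theta(\lambda_p)
\]
for all $\cP$ and all exact $\rho$. Each $\theta$ vanishes on the elements with non-trivial image in $\Delta$, and satisfies $\langle\theta,1\rangle\le b$.

Suppose that $\alpha$ is the restriction of a surjection $\cG_T\to G(\ell)$. Then some $\theta$ has $\langle\theta,1\rangle=b$, and every such $\theta$ is a permutation character with $c_\theta>0$.
\end{proposition}

\begin{proof}
We first consider the assignments $(g_p)$ in which a given set $\mathcal T$ of types occurs. Let $H$ be the normal subgroup generated by these types. There is no contribution unless $\phi_0(F_\emptyset)H=G(\ell)$ and $\alpha(\tau_j)\in H\phi_0(z_j^0)$ for all $j$, so assume this. Then every such assignment is a colouring, and $\phi(M)=H$. Extend $\phi_0$ to $\widehat F_\emptyset$ by projection and put
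\[
E_H:=\{(h,f)\in G(\ell)\times\widehat F_\emptyset: h\equiv\phi_0(f)\bmod H\}.
\]
This extension of $\widehat F_\emptyset$ by $H$ acts on $I(G)\cap H$ by $(h,f)*g=hg^{1/\kappa(f)}h^{-1}$, with $b_H$ orbits. We will construct at most $C^{|T|}$ monomial representations $\beta$ of $E_H$. Each has a basis $(e_g)_{g\in I(G)\cap H}$ with $\gamma e_g\in\langle\zeta_\ell\rangle e_{\gamma*g}$, and they satisfy
\begin{equation}\label{eModel}
\overline W_\phi(\rho)=\sum_\beta c_\beta\prod_{p\in\cP}\frac1{|H|}\sum_{\substack{\gamma\in E_H\\ \gamma\mapsto\lambda_p}}\langle\gamma e_{g_p},e_{g_p}\rangle,\qquad |c_\beta|\le|G|.
\end{equation}

Let $\zeta_\ell\notin K$. Then $U(M')=(M')^s\times M^\cP$. So in the average the $\phi(z_j)$ and $\phi(y_p)$ are independent, and uniform in cosets of $H'$ and $H$ respectively. We detect the conditions on the $z_j$ with the characters $\beta$ of $(H/H')^s$. If $\lambda_p=(\mathbf a_p,\cdot)$, then $z_j\equiv\prod_p(a_{p,j}x_p)\cdot z_j^0\bmod M'$. This gives (\ref{eModel}) with
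\[
c_\beta=|H|^{-s}\beta\big((\phi_0(z_j^0)\alpha(\tau_j)^{-1})_j\big),\qquad \gamma e_g=\beta(\mathbf ag)\,e_{\gamma*g}\ \text{ for }\gamma=(h,(\mathbf a,y)).
\]
The group law of $\widehat F_\emptyset$ shows that this is a representation.

Let $\zeta_\ell\in K$ and put $D=D_\phi$, so that $F/D=E_H$. By Lemma \ref{lAdm}$(c)$, we can compute $\overline W_\phi$ from (\ref{eAv}) with $U=M^\bullet$ and $U_1=D^\bullet$. If $W_\phi(\rho u)=1$, then $r(\rho u)\in D\cap[M]$. As $F$ and $F/M$ are free, the inflation-restriction sequence identifies $H^2(E_H,\mu)$ with the cokernel of $\Hom_F(M,\mu)\to\Hom_F(D,\mu)$. This cokernel is the dual of $(D\cap[M])/[D]$. Since $\phi([M])=[H,G]$, we obtain
\begin{equation}\label{eIndex}
\big[[M]:[D]\big]=|[H,G]|\cdot|H^2(E_H,\mu)|\le C^{|T|},
\end{equation}
where the bound follows from the Hochschild--Serre sequence for $E_H=H\rtimes F_\emptyset$.

We detect $r(\rho u)\in[D]$ with the characters $\beta\in H^2(E_H,\mu)$. The value $\beta(r(\rho u))$ is the word $r$ evaluated on lifts to the extension $E_\beta$ of $E_H$ by $\mu$. The factors at $T$ contribute a root of unity $\omega_\beta$. By (G3) it does not depend on the lifts, so it depends only on $\alpha$ and $\beta$. For the other factors, fix lifts $\tilde g\in E_\beta$ of order $\ell$. The action $*$ of $E_\beta$ on the preimage of $H$ fixes $\mu$ and factors through $E_H$. Put $\gamma e_g=\zeta e_{\gamma*g}$ if $\gamma*\tilde g=\zeta\cdot\widetilde{\gamma*g}$. If $y_p$ maps to $\gamma$, the condition and the factor at $p$ together contribute $\langle\gamma e_{g_p},e_{g_p}\rangle$. This gives (\ref{eModel}) with $c_\beta=|[H,G]|\,|H|^{-s}\omega_\beta$.

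Now sum (\ref{eModel}) over the assignments with set of types $\mathcal T$, by inclusion-exclusion over the subsets $\mathcal T_1\subseteq\mathcal T$. Summing the factor at $p$ over all $g_p$ with type in $\mathcal T_1$ gives $\theta(\lambda_p)$. Here $\theta$ is the character of $\widehat F_\emptyset$ on the $H$-invariants in the span of these $e_g$. An element with non-trivial image in $\Delta$ fixes no $g$, so $\theta$ vanishes on it.

Each orbit supplies at most one invariant vector, so $\langle\theta,1\rangle\le b$. Equality forces $\mathcal T_1=\mathcal T$ to contain all types, and the representation to be isomorphic to the permutation representation. Finally, let $\alpha$ come from a surjection. Then $\phi_0$ is onto and $\alpha(\tau_j)=\phi_0(z_j^0)$, so equality is attained for trivial $\beta$. All $c_\beta$ are positive, where for $\zeta_\ell\in K$ we use $\omega_\beta=\beta(r(\rho^0))=1$.
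\end{proof}

\begin{proposition}\label{pUpper}
Let $\phi$ be any colouring and put $H=\phi(M)$. Then $\overline W_\phi(\rho)$ and $\widetilde W_\phi(\rho)$ are both at most
\[
C^{|T|}\prod_{p\in\cA}\frac{\#\{\gamma\in E_H:\gamma\mapsto\lambda_p,\ \gamma*g_p=g_p\}}{|H|}.
\]
\end{proposition}

\begin{proof}
For $\overline W_\phi$ this follows from (\ref{eModel}). The product bounds $\EE_{u\in U}W_\phi(\rho u)$ whenever $U_p=M$ for all $p\in\cA$. This settles $\widetilde W_\phi$ if $\zeta_\ell\notin K$.

If $\zeta_\ell\in K$, let $U$ have the factor $M$ at each $p\in\cA$ and the factor $M_\cA$ elsewhere. Then $\widetilde W_\phi=\Av_UW_\phi$ by Lemma \ref{lAdm}$(c)$. Apply (\ref{eAv}) with $U_1=U\cap U(D_\phi)$. We have $\partial U=[M_\cA]$ and $\partial U_1\supseteq[M_\cA\cap\ker\phi]$. The group $F/M_\cA$ is free of rank at most $C|T|$, so the index is at most $C^{|T|}$, as in (\ref{eIndex}).
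\end{proof}

\section{Analytic tools}\label{sAna}
Let $\cL$ be a large integer and let $Y$ satisfy $\cL\le\log\log Y\le\cL+2$. Put
\[
Z:=\exp(\cL^{2\nu+10}),\qquad\eta:=\exp(-\cL^2).
\]
We fix a constant $C_1$, to be chosen in Section \ref{sProof}. We assume that $|T|\le C_1\cL$ and that the primes of $T$ have norm at most $Z$.

\subsection{Equidistribution in boxes}
Write $\Delta_L$ for the absolute discriminant of $L$. Following \cite{LOS}, call a non-trivial Galois extension $L/K$ \emph{$\varepsilon$-bad} if some faithful irreducible character $\chi$ of $\Gal(L/K)$ satisfies
\[
\Big|\sum_{\Nm p\le x}\chi(p)\Big|\ge\frac{x}{\log x}\exp\left(-\min\Big(\frac{\sqrt\varepsilon}{18},\frac1{29\sqrt{[L:\Q]}}\Big)\sqrt{\log x}\right)
\]
for some $x\ge(\log\Delta_L)^{2+[L:K]/(2\varepsilon)}$.

\begin{theorem}[{\cite[Theorem 1.9]{LOS}}]\label{tLOS}
For $d\ge2$ there is $C_2=C_2(K,d)$ with the following property. For all $0<\varepsilon<1$ and $Q\ge3$, the number of $\varepsilon$-bad $L/K$ with $[L:K]\le d$ and $\Delta_L\le Q$ is at most $Q^{\varepsilon(1+C_2/\sqrt{\log\log Q})}(\log Q)^{C_2}$.
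\end{theorem}

Let $d$ be a sufficiently large constant, and consider the Galois extensions of degree at most $d$ with at most $2C_1\cL$ ramified primes. If $q$ is a ramified prime of largest norm, then $\Delta_L\le\Nm q^{C_3\cL}$ for a constant $C_3$. Put $\varepsilon=1/(8C_3\cL)$. We call $q$ \emph{exceptional} if $\Nm q>Z$ and $q$ arises in this way from an $\varepsilon$-bad extension. By Theorem \ref{tLOS}, there are at most $\sqrt x$ exceptional primes of norm at most $x$.

An \emph{interval} is the set of non-exceptional primes with $\Nm p\equiv1\bmod\ell$ and $x<\Nm p\le(1+\eta)x$, where $x=Z(1+\eta)^i\le Y$ for an integer $i\ge0$. By the prime ideal theorem it has $\gg\eta x/\log x$ elements.

Let $\chi$ be an irreducible Artin character that cuts out one of the above extensions. Suppose that its ramified primes are non-exceptional and of norm at most $2Y$, and that one of them has norm above $Z$. Then the extension is not $\varepsilon$-bad, and $(\log\Delta_L)^{2+d/(2\varepsilon)}\le Z$. So for every interval $\Omega$,
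\begin{equation}\label{eCheb}
\left|\EE_{p\in\Omega}\,\chi(p)\right|\le\exp(-\cL^{\nu+3}).
\end{equation}

\begin{proposition}\label{pBox}
Let $\Omega_1,\dots,\Omega_k$ be distinct intervals with $k\le C_1\cL$. Let $\phi$ be a colouring of $[k]$ whose rare elements come first. Take a random presentation on $\Omega_1\cup\dots\cup\Omega_k$, in this order, and let $\rho$ be its restriction to a uniformly random point of $\prod_i\Omega_i$. Then
\[
\EE\,W_\phi(\rho)=\EE\,\widetilde W_\phi(\rho)+O(\eta).
\]
If $\phi$ is good, then also $\EE\,W_\phi(\rho)=\EE\,\overline W_\phi(\rho)+O(\eta)$.
\end{proposition}

\begin{proof}
The first complex of the chain has $O(\cL^\nu)$ sets, all of bounded size. So the chain has $O(\cL^\nu)$ steps, and in each step $\xi$ takes at most $\exp(C\cL^{\nu+1})$ values. By Proposition \ref{pStep}, it suffices to bound the mean of $\mathbf 1_{\xi(\rho)=\xi}\,f_\xi$ by $\exp(-\cL^{\nu+2})$ for each step and each $\xi$.

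Fix the presentation and the coordinates outside $J$. The indicator is a product of functions, each of which omits a coordinate in $J$. Applying the Cauchy--Schwarz inequality once for each coordinate in $J$ removes these functions; this is the box norm inequality, see \cite{Gowers}. So the $2^{|J|}$-th power of the mean is at most the expectation of
\[
\big(\EE_{p\in\Omega}\,g(\lambda^{(p)})\big)^2,\qquad\text{where}\quad g(\lambda):=\prod_{\omega\in\{0,1\}^{J^-}}f_\xi(\rho|_{\mathbf q^\omega},\lambda|_{\mathbf q^\omega}).
\]
Here $\Omega$ is the last interval in $J$, and $q_i^0,q_i^1\in\Omega_i$ are independent uniform primes for $i\in J^-$. They form a set $\mathcal Q$ with vertices $\mathbf q^\omega=(q_i^{\omega_i})_i$. The element $\lambda^{(p)}\in\widehat F_{\mathcal Q}$ is the linear part of the presentation restricted to $\mathcal Q\cup\{p\}$. At a cost of $O(Z^{-1/2})$ we may assume that $q_i^0\ne q_i^1$ for all $i$.

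Condition on $\mathcal Q$ and on all choices made before $\Omega$. By (\ref{eLaw}), the $\lambda^{(p)}$ are independent, so the average over $p$ has variance $O(Z^{-1/2})$. The function $g$ factors through a quotient of the kind described in Proposition \ref{pStep}$(i)$. The irreducible representations of such a group have bounded dimension, and hence bounded image; this determines our choice of $d$. By (\ref{eLaw}),
\[
\EE\,g(\lambda^{(p)})=\sum_\chi\langle g,\chi\rangle\,\chi(p),
\]
where $\chi$ runs over the at most $C^{|T|}$ irreducible characters of the quotient that factor through $\varpi_{\mathcal Q}$.

Consider the subgroup $\widehat B$ at one vertex. Since $J^-\neq\emptyset$, it restricts trivially to $\widehat F_\emptyset$. It also restricts trivially to every other vertex, so $g$ has mean zero on its cosets by Proposition \ref{pStep}$(ii)$. Therefore $\langle g,\chi\rangle=0$ if $\chi$ is unramified on $\mathcal Q$. All other $\chi$ satisfy (\ref{eCheb}), and the required bound follows.
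\end{proof}

\subsection{Sums of Artin characters}
For a finite set of primes $\cP$, put $\Nm\cP=\prod_{p\in\cP}\Nm p$.

\begin{lemma}\label{lSums}
Let $\theta$ be the character of a representation of $\widehat\cG_T$ of bounded dimension and bounded image, and put $j=\langle\theta,1\rangle$. Let $\sqrt Y\le x\le Y$, and let $\cP$ run over the sets of primes of norm above $Z$.

$(a)$ There is a polynomial $Q_\theta$ of degree less than $j$, depending only on $\theta$ and $\cL$, such that
\[
\sum_{\Nm\cP\le x}\prod_{p\in\cP}\theta(p)=xQ_\theta(\log x)+O(\eta x).
\]

$(b)$ If $T=S$, the coefficients of $Q_\theta$ are $O(\cL^C)$. If moreover $\theta$ is a non-zero permutation character, the coefficient in degree $j-1$ is at least $\cL^{-C}$.

$(c)$ If $\theta$ is a permutation character, then $\sum_{\Nm\cP\le x}\prod_{p\in\cP}(\theta(p)+1/\cL)\ll\cL^Cx(\log x)^{j-1}$.
\end{lemma}

\begin{proof}
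The finite quotients of $\widehat\cG_T$ are supersolvable. So $L(w,\theta)$ is $\zeta_K(w)^j$ times a product of entire Hecke $L$-functions, of bounded degree and of conductor at most $Z^{C\cL}$. The Dirichlet series in $(a)$ is the product of $L(w,\theta)$, the inverse Euler factors with $\Nm p\le Z$, and a factor $1+O(Z^{-1/2})$. For $\mathrm{Re}(w)\ge1-1/\log Z$, the finite Euler product lies between $\cL^{-C}$ and $\cL^C$ in absolute value.

By the convexity bound \cite{Rademacher}, the series is $O(\exp(C\cL))$ in the part of this half-plane where $|\mathrm{Im}(w)|\le Z$ and $|w-1|\ge1/\log Z$. Apply Perron's formula with height $Z$ and move the contour to $\mathrm{Re}(w)=1-1/\log Z$. This gives $(a)$, with main term the residue at $w=1$. For $T=S$ there are only finitely many $\theta$, and $(b)$ follows from Cauchy's estimates.

By Shiu's theorem \cite{Shiu}, the sum in $(c)$ is
\[
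\ll\frac x{\log x}\exp\Big(\sum_{Z<\Nm p\le x}\frac{\theta(p)+1/\cL}{\Nm p}\Big)\ll\frac x{\log x}\,L\Big(1+\frac1{\log x},\theta\Big).
\]
The last factor is a product of $j$ Dedekind zeta values, for fields with $\log\Delta_L\le\cL^C$. By the convexity bound, each of them is $O(\cL^C\log x)$.
\end{proof}

\section{Proof of the main theorem}\label{sProof}
\begin{proof}[Proof of Theorem \ref{tMain}]
Define the height of a surjection $\psi:G_K\to G$ to be the norm of the discriminant of the associated degree $n$ field, raised to the power $a(G)$. Let $\mathcal N(Y)$ count the surjections of height at most $Y$. Then $N(X,G,K)$ is a fixed positive multiple of $\mathcal N(X^{a(G)})$.

A ramified prime $p\notin S$ contributes $\Nm p$ to the height if its inertia is generated by an element of $I(G)$, and in that case $\Nm p\equiv1\bmod\ell$. Otherwise it contributes at least $\Nm p^{1+a(G)}$. By counting generators of the maximal nilpotent quotient at the primes dividing $|G|$, we see that at most $C^{|\Sigma|}$ maps $\psi$ are unramified outside $\Sigma$.

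Call a quantity \emph{negligible} if it is $O(Y(\log Y)^{b'-1})$. For $C_1$ large, the sum of $C^{|\Sigma|}$ over the sets with $\Nm(\Sigma-S)\le Y$ and $|\Sigma|>C_1\cL$ is negligible. So is the number of $\psi$ ramified at a prime of norm above $Z$ whose inertia is not generated by an element of $I(G)$.

\medskip
\emph{Splitting into boxes.} To each remaining $\psi$ we attach a \emph{base} $(T,\psi_1,\alpha)$ and a set $\cP$. Here $T$ consists of $S$ and the ramified primes of norm at most $Z$, and $\cP$ is the set of the other ramified primes. The map $\psi_1$ is the component of $\psi$ in $G(\ell')$, which is unramified outside $T$. The tuple $\alpha$ lists the restrictions to the $\cG_v$, $v\in T$, of the component in $G(\ell)$. We sum over all bases with $|T|\le C_1\cL$ and $\psi_1$ surjective that are ramified at every prime of $T-S$.

The height is $m\Nm\cP$, where $m$ depends only on the base and is unchanged by conjugating the $\alpha_v$. We have $\Nm(T-S)\le m\le Z^{C\cL}\le\sqrt Y$, and
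\begin{equation}\label{eBases}
\sum_{\text{bases}}\frac{C^{|T|}}m\ll\prod_{\Nm p\le Z}\Big(1+\frac C{\Nm p}\Big)\ll\cL^C.
\end{equation}

A \emph{box} is a product of at most $C_1\cL$ distinct intervals, all of whose points satisfy $m\Nm\cP\le Y$. A set $\cP$ with $m\Nm\cP\le Y$ that lies in no box has more than $C_1\cL$ elements, or contains an exceptional prime, or contains two primes of one interval, or has $m\Nm\cP>(1+\eta)^{-C_1\cL}Y$. Weighted by $C^{|T|+|\cP|}$, the first case is negligible by the choice of $C_1$. The other three contribute $O(\eta^{1/3}Y)$, where in the last case we use the Cauchy--Schwarz inequality. We may therefore restrict to boxes, both in $\mathcal N(Y)$ and in the sum $\mathcal N_1(Y)$ below.

Fix $T$, $\psi_1$, the conjugacy classes of the $\alpha_v$, a box, and a type for each of its intervals. For a point $\cP$ of the box, the number of corresponding $\psi$ is $\sum_\alpha\sum_\phi W_\phi(\rho)$, where $\phi$ runs over the colourings with these types. This holds for every presentation $\rho$ on $\cP$. So we may put the rare intervals first, take a random presentation, and apply Proposition \ref{pBox} to each $\alpha$ and $\phi$. The errors add up to $O(\eta Y(\log Y)^C)$. In this way $W_\phi$ is replaced by $\EE\,\overline W_\phi$ if $\phi$ is good, and by $\EE\,\widetilde W_\phi$ otherwise.

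By (\ref{eLaw}), the $\lambda_p$ are independent and their law does not depend on the order. For a character $\theta$ of $\widehat F_\emptyset$ we have $\EE\,\theta(\lambda_p)=\theta^\circ(p)$, where $\theta^\circ$ is the character of $\widehat\cG_T$ on the invariants of $\ker\varpi_\emptyset$. We have $\langle\theta^\circ,1\rangle=\langle\theta,1\rangle$, and $\theta^\circ$ is a permutation character if $\theta$ is.

\medskip
\emph{The colourings that are not good.} These satisfy $b_{H_\cA}\le b'$, by the definition of $b'(G,K)$. Sum Proposition \ref{pUpper} over the colourings with given $\cA$, $H_\cA$ and $H$, and take expectations. The result is at most $C^{|T|}\prod_{p\in\cA}\theta^\circ(p)$. Here $\theta$ is the permutation character of $\widehat F_\emptyset$ on the $H$-orbits in $I(G)\cap H_\cA$, so $\langle\theta,1\rangle=b_{H_\cA}$. Since $|\cP-\cA|$ is bounded, the sum over $\cA$ is at most
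\[
C^{|T|}\cL^C\prod_{p\in\cP}\big(\theta^\circ(p)+1/\cL\big).
\]
By Lemma \ref{lSums}$(c)$ and (\ref{eBases}), these colourings contribute $O(\cL^CY(\log Y)^{b'-1})$, whether they are weighted by $\widetilde W_\phi$ or by $\overline W_\phi$. Hence
\begin{equation}\label{eCompare}
\mathcal N(Y)=\mathcal N_1(Y)+O\big(\cL^CY(\log Y)^{b'-1}\big),\qquad \mathcal N_1(Y):=\sum_{\text{bases}}\ \sum_{\Nm\cP\le Y/m}\ \sum_\phi\EE\,\overline W_\phi,
\end{equation}
where $\cP$ runs over all sets of primes with $\Nm p>Z$ and $\Nm p\equiv1\bmod\ell$.

\medskip
\emph{The polynomial.} For the characters of Proposition \ref{pModel}, we have $\theta^\circ(p)=0$ unless $\Nm p\equiv1\bmod\ell$. So Lemma \ref{lSums}$(a)$ and (\ref{eBases}) give $\mathcal N_1(Y)=YP_\cL(\log Y)+O(\cL^C\eta Y)$, where
\[
P_\cL(x):=\sum_{\text{bases}}\frac1m\sum_\theta c_\theta Q_{\theta^\circ}(x-\log m)
\]
has degree less than $b$ and depends only on $\cL$.

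Both $P_\cL$ and $P_{\cL+1}$ can be used when $\cL+1\le\log\log Y\le\cL+2$. By (\ref{eCompare}), their difference is $O(\cL^Cx^{b'-1})$ for $e^{\cL+1}\le x\le e^{\cL+2}$. So its coefficient in degree $j$ is $O(\cL^Ce^{(b'-1-j)\cL})$. For $j\ge b'$, the coefficient of $P_\cL$ therefore converges as $\cL\to\infty$, with an error of this size. For $j<b'$, the coefficient itself is $O(\cL^{C+1}e^{(b'-1-j)\cL})$. Let $P_\infty$ have the real parts of these limits as its coefficients in degrees $j\ge b'$, and zero coefficients otherwise. Then
\begin{equation}\label{eFinal}
\mathcal N(Y)=YP_\infty(\log Y)+O\big(Y(\log Y)^{b'-1}(\log\log Y)^C\big).
\end{equation}

\medskip
\emph{The leading coefficient.} Every term of $\mathcal N_1(Y)$ is non-negative. By the choice of $S$, there is a base with $T=S$ that comes from a surjection $G_K\to G$. By Proposition \ref{pModel} and Lemma \ref{lSums}$(b)$, this base alone contributes $\gg\cL^{-C}Y(\log Y)^{b-1}$. Since $b'\le b-1$, this exceeds the error terms in (\ref{eCompare}) and (\ref{eFinal}), and it exceeds $Y(\log Y)^{b-2}$ by an unbounded factor. So $P_\infty$ has degree $b-1$ and positive leading coefficient. Substituting $Y=X^{a(G)}$ completes the proof.
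\end{proof}

\end{document}
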